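# Disorder-induced Kosterlitz–Thouless phase of two-dimensional hard-core bosons and its quantum critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hard-core bosons on the square lattice, with hopping $J=1$ and a Gaussian random potential of mean $\mu_0$ and variance $\sigma^2$. We prove that the model has a Kosterlitz–Thouless (KT) phase at positive temperature, and we locate its edge to leading order at weak disorder:

$$|\mu_0|=4+\frac{1+o(1)}{4\pi}\,\sigma^2\log\frac1{\sigma^2}.$$

Just inside this curve, at all sufficiently low temperatures, the superfluid density is positive and the correlation function decays no faster than a small power. Outside it, the correlation function decays faster than every power at every temperature. The clean model is an insulator for $|\mu_0|>4$, so disorder creates a KT phase there. We also discuss the percolation picture of the transition.

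## 1. Introduction

In two dimensions, superfluidity at positive temperature takes the form of a KT phase [1]. It is recognized by a superfluid (SF) density $\rho_s\ge 2T/\pi$ and by algebraic decay of correlations.

For classical XY and Villain models, this phase was established by Fröhlich and Spencer [2], and later by other methods [3]. It survives quenched dilution [4]. Less is known for quantum particles. Reflection positivity gives ground-state order for hard-core bosons at half filling [5], but a random potential destroys that symmetry. Heeney, Lis, Ryan and Ueltschi recently proved a Simon–Lieb inequality valid in any potential [6]. Condensation of the clean dilute hard-sphere gas has been proved in three dimensions [7]. We know of no published proof of a KT phase for hard-core lattice bosons.

Disordered bosons have a quantum critical point (QCP) between the SF and Bose-glass phases [8]. Kuroyanagi, Tsukamoto and Tsubota [9] simulated the hard-core model with Gaussian disorder at $\mu_0=-2J$. They found that the KT phase survives, that $T_{\rm KT}$ falls as $\sigma^2$ grows, and that it vanishes at $\sigma_c^2\approx11.2$ for $J=1/2$. Later simulations refined the critical exponents [10]. Dilute disordered gases have been treated by scaling arguments [11], and enhancement of superfluidity by disorder has been seen numerically for soft-core bosons [12]. None of these works proves that the KT phase exists or determines its boundary rigorously.

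We do both near the edge of the one-particle band. Section 2 states the result and Section 3 proves it. Section 4 discusses percolation and the limits of the result, and Section 5 concludes.

## 2. Model and method

On the $L\times L$ torus, let

$$H=-\sum_{\langle x,y\rangle}(b_x^\dagger b_y+b_y^\dagger b_x)+\sum_x(\mu_0+v_x)n_x ,$$

where $n_x\in\{0,1\}$ and the $v_x$ are independent $N(0,\sigma^2)$ variables. We use the grand-canonical state at temperature $T=1/\beta$. As in [9, 13], $\rho_s=\frac T2\langle W^2\rangle$, where $W$ is the winding vector of the world lines. Let $G(x)$ be the disorder average of $\langle b_x^\dagger b_0\rangle$.

**Theorem.** Fix $A\ge1$ and $\eta>0$. There is $\delta_0>0$ with the following property. Let

$$0<\delta<\delta_0,\qquad \lambda=\log(1/\delta),\qquad \xi=\delta^{-1/2},\qquad \sigma^2\le A\delta/\lambda .$$

**(a)** Let $|\mu_0|=4+\sigma^2\lambda/4\pi-\delta$. Uniformly in $0<T\le\delta/\lambda^2$, the probability that $\rho_s\ge\delta$ tends to one as $L\to\infty$. Moreover, for large $L$ and an absolute constant $C_1$,

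$$\sum_{|y-x|\le C_1\xi}G(y)\ \ge\ \tfrac12\,(|x|/\xi)^{-\eta}\qquad(2C_1\xi\le|x|\le L/10).$$

**(b)** Let $|\mu_0|\ge4+\sigma^2\lambda/4\pi+\delta$ and $\sigma\ge\delta$. Then, for all $T>0$ and all $L$,

$$G(x)\le C\exp\big[-c\,(|x|/\lambda^2\xi)^{1/6}\big].$$

By particle–hole symmetry we take $\mu_0>0$. Put $V=v+\sigma^2\lambda/4\pi$. In case (a) the one-particle Hamiltonian is $h=-\Delta+V-\delta$.

Let $w$ be the measure on continuous-time random-walk paths with counting measure on the starting point, jump rate one per bond, and weight $\exp[-\int(\mu_0-4+v)\,dt]$. The entries of $e^{-tH}$ are $w$-integrals over families of paths that never meet. Requiring them also to avoid some given paths can only decrease these entries.

The proof of (a) selects a few world lines in a short time window and shows that their conditional law is that of an integer current on a coarse lattice. Sparse bonds of this lattice are frozen. We then show that such a current fluctuates on all scales.

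Several ideas come from earlier work:

- The transformation in Section 3.1 is used for the continuum Anderson model by Hairer and Labbé [14].
- The subdivision and insertion arguments in Section 3.2 descend from Dyson and from Lieb and Yngvason [15]. Related arguments, and resampling in a short window, appear in [7].
- Section 3.3 is a probabilistic substitute for the expansion of [2]. It uses Pfister's two-sided shift [16] and the sparse-set hierarchy of [17], and is close in spirit to [18].
- Section 3.7 is a multiscale analysis in the style of [19].

Constants $c,C$ are absolute unless stated otherwise. We always take $\delta$ small after fixing the other parameters, and then take $L$ large.

## 3. Calculation and results

### 3.1 One particle in the random potential

**Lemma 1.** There is a stationary field $u>0$, with $u_x$ determined by $v$ within distance $3\xi$ of $x$, with the following property. Call $x$ *regular* if

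$$\tfrac12\le u_x\le2,\qquad |V_x-(\Delta u)_x/u_x|\le\delta/100 .$$

A given ball of radius $\lambda^3\xi$ is entirely regular, except with probability $\exp(-c\lambda^{1/8})$.

*Proof.* Constants here depend on $A$. The lattice potential kernel satisfies $\Delta\mathfrak a=\mathbf 1_0$ and $\mathfrak a(x)=\frac1{2\pi}\log|x|+c'+O(|x|^{-2})$. Multiply $\frac1{2\pi}\log\xi+c'-\mathfrak a$ by a smooth cutoff equal to $1$ for $|x|\le\xi/2$ and to $0$ for $|x|\ge\xi$. The resulting kernel $g$ obeys

$$-\Delta g=\mathbf 1_0-j,\quad |j|\le C\delta,\quad|\nabla j|\le C\delta/\xi,\quad |\nabla^i g|\le C(1+|x|)^{-i}\ \ (i=1,2).$$

Also $\|\nabla g\|_2^2=g(0)-\langle g,j\rangle=\lambda/4\pi+O(1)$. Define

$$\psi=-g*v,\quad q_x=\tfrac12\sum_{y\sim x}(\psi_y-\psi_x)^2,\quad\tilde q=q-Eq,\quad\psi'=g*\tilde q,\quad u=e^{\psi+\psi'}.$$

Since $Eq=\sigma^2\|\nabla g\|_2^2$, expanding the exponential gives

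$$V-\Delta u/u=O(\sigma^2)+j*v-j*\tilde q+O\big(|\nabla\psi||\nabla\psi'|+|\nabla\psi'|^2+|\nabla\psi|^3\big).\tag{1}$$

The covariance of $q$ has range $3\xi$ and is at most $C\sigma^4\log^2[8\xi/(1+|x-y|)]$, so its $\ell^2$ norm is at most $C\sigma^4\xi$. By Young's inequality, for any kernel $g'$, the standard deviation of $g'*\tilde q$ is at most $C\sigma^2\xi^{1/2}\|g'\|_{4/3}$. It is also at most $C\sigma^2\lambda\|g'\|_1$, which we use for $g'=\nabla^2g$. Up to constants, we obtain these bounds $s_F$ on standard deviations:

| $F$ | $\psi$ | $j*v$ | $\psi'$ | $j*\tilde q$ | $\nabla\psi'$ |
|---|---|---|---|---|---|
| $s_F$ | $\lambda^{-1/2}$ | $\delta\lambda^{-1/2}$ | $\lambda^{-1}$ | $\delta\lambda^{-1}$ | $\delta^{1/2}\lambda^{-1}$ |

In each case $\nabla F$ has standard deviation at most $\lambda^3s_F/\xi$.

These fields are Gaussian polynomials of degree at most two, so they have exponential tails. A union bound over all sites gives $|\nabla F|\le\lambda^5s_F/\xi$ on the ball. A union bound over a net of spacing $\xi/\lambda^6$ then gives $|F|\le\lambda^{1/8}s_F$, with the stated exceptional probability. Finally, $\nabla\psi$ is Gaussian with variance $O(\delta)$, so $|\nabla\psi|\le\delta^{1/2}\lambda^{5/8}$ on the ball, outside a still smaller event. Hence $u=1+o(1)$, and the right side of (1) is $o(\delta)$. ∎

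For $f$ supported on regular sites,

$$\langle f,hf\rangle=\sum_{\langle x,y\rangle}u_xu_y\Big(\frac{f_x}{u_x}-\frac{f_y}{u_y}\Big)^2+\sum_x\Big(V-\frac{\Delta u}u-\delta\Big)_xf_x^2 .\tag{2}$$

Truncate $u$ to $[\frac12,2]$, and let the *reference walk* jump from $x$ to $y$ at rate $u_y/u_x$. It is uniformly elliptic and reversible for $u^2$. On paths of duration at most $4\xi^2$ through regular sites, its law and $w$ agree up to a constant factor.

We use the standard estimates for such walks [20]. For $1\le t\ll L^2$ and $|x-y|\le t$, its kernel satisfies

$$ct^{-1}e^{-C|x-y|^2/t}\le p_t(x,y)\le Ct^{-1}e^{-c|x-y|^2/t}.$$

It travels a distance $r\le t$ by time $t$ with probability at most $Ce^{-cr^2/t}$. The function $tp_t(\cdot,y)$ is uniformly Hölder continuous on the scales $\sqrt t$ in space and $t$ in time.

Let $a=\lceil C_0\xi\rceil$, where $C_0\ge2$ is fixed in Lemma 4. Divide the torus into $\ell\times\ell$ boxes with sides $a$ or $a+1$, with $\ell$ even, and colour them black and white. From now on a *bond* joins two adjacent boxes and is oriented from black to white.

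A bond is *calm* if all sites within $10\lambda\xi$ of it are regular. A piece of world line is *tame* if, during $[-2\xi^2,2\xi^2]$, it has diameter at most $\lambda\xi$ and comes within $10Da$ of a calm bond. Here $D$ is a large absolute constant.

Fix $\epsilon\le1$ and let $t=\epsilon\xi^2$. For $|x-y|\le5a$ near a calm bond, restrict $w$ to paths of duration $t$ from $x$ to $y$ that stay within $Da$ of $x$. Normalize this restriction to a probability measure $Q_{xy}$.

**Lemma 2.** The mass of the restriction is at least $\kappa_t=c(\epsilon)/a^2$. Let $\zeta$ have law $Q_{xy}$, and let $\gamma$ range over paths through regular sites on a containing time interval of length at most $2\xi^2$. For $1\le r\le\lambda$,

$$(Q_{xy}\otimes w)\big(\gamma\text{ meets }\zeta,\ \operatorname{diam}\gamma\ge(r-1)a\big)\le C\,\frac t\lambda\,e^{-cr},\tag{3}$$

where $C$ and $c$ do not depend on $\epsilon$.

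*Proof.* The Gaussian bounds show that a reference bridge stays within $Da$ with probability at least $1/2$, if $D$ is large. This gives the mass bound. It also lets us replace $\zeta$ by a reference bridge and $\gamma$ by a stationary reference walk. By time reversal, we need only consider meetings in the first half of the bridge and within $Da$ of $x$.

Condition on the first such meeting, at a site $z$. Hölder continuity shows that, for $1\le t'\le\sqrt t$ and $|z'-z|\le\sqrt{t'}$, the bridge is at $z'$ a time $t'$ later with probability at least $\frac12p_{t'}(z,z')$. The conditional expected time spent together is therefore at least $c\int_1^{\sqrt t}dt'/t'\ge c\lambda$. The unconditional integral of the time spent together is at most $Ct$. This proves (3) for $r=1$.

A large diameter requires a large excursion after or before the meeting. In the first case, the Markov property supplies a factor $Ce^{-cr}$. In the second case, reversibility supplies the same factor in the integral of the time spent together. ∎

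### 3.2 Bounds on the density

In this subsection the potential is fixed and we are in case (a).

**Lemma 3.** Let $I\subset[-\xi^2,\xi^2]$ be an interval. For every nonnegative function $\Phi$ of $k$ paths on $I$,

$$\Big\langle\sum_{\gamma_1,\dots,\gamma_k\ \text{distinct, tame}}\Phi(\gamma_1,\dots,\gamma_k)\Big\rangle\le(C\delta\lambda)^k\int\Phi\,dw^{\otimes k}.$$

*Proof.* Let $B_{\mathbf x}=b_{x_1}\cdots b_{x_k}$ and $\Gamma_k(\mathbf x)=\langle B_{\mathbf x}^\dagger B_{\mathbf x}\rangle$. For a real eigenvector $F$ of $H$, put $F_S(\mathbf x)=F(S\cup\mathbf x)$, with value zero if any two particles coincide. Jensen's inequality gives the energy–entropy bound $\langle B^\dagger[H,B]\rangle\ge T\Gamma_k\log\Gamma_k$. Evaluating the commutator, and averaging over eigenvectors with Gibbs weights, we get

$$\sum_i\Big\langle\sum_SF_S\,h_iF_S\Big\rangle(\mathbf x)\le T\Gamma_k\log\frac1{\Gamma_k}\le\delta(k\Gamma_k+\delta^k).\tag{4}$$

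Take centres $z_i$ whose $5\lambda\xi$-neighbourhoods are regular, and set $\chi_i(x)=(e^{-|x-z_i|/\xi}-\delta^4)_+$. Let $M_k$ be the supremum over such centres of $\sum_{\mathbf x}\Gamma_k(\mathbf x)\prod_i\chi_i(x_i)^2$, with $M_0=1$. Multiply (4) by $\prod_i\chi_i^2$ and sum over $\mathbf x$.

Moving $\chi_i$ through $h_i$ costs at most $C\delta(M_k+M_{k-1})$. This follows from $|\nabla\chi_i|^2\le C\delta(\chi_i^2+\delta^8)$ and $\Gamma_k\le\Gamma_{k-1}$.

Now tile the lattice by cells with sides of order $\xi/\sqrt{K\lambda}$, where $K$ is a large constant. Effective resistances within a cell are at most $C\lambda$. Thus a function $f$ vanishing somewhere in a cell obeys $\sum|\nabla f|^2\ge cK\delta\sum f^2$ there. In view of (2), apply this to $\chi_iF_S/u$ in every cell that meets $S$.

Given the occupied sites and the other $x_j$, at most one choice of $x_i$ per cell leaves that cell disjoint from $S$. The omitted terms therefore total at most $M_{k-1}\sum_{\rm cells}\max\chi_i^2\le CK\lambda M_{k-1}$. Altogether,

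$$(cK-C)M_k\le CK^2\lambda M_{k-1}+C^k .$$

Fixing $K$ large yields $M_k\le(C\lambda)^k$.

Extend $I$ by $\xi^2$ at each end, to total length $t\le4\xi^2$. If we drop the requirement that the other particles avoid the $k$ chosen paths, the intensity of these paths is at most $w^{\otimes k}$ times

$$Z^{-1}\operatorname{Tr}\big[e^{-(\beta-t)H}B_{\mathbf y}^\dagger e^{-tH}B_{\mathbf x}\big]\le\big[\Gamma_k(\mathbf x)\Gamma_k(\mathbf y)\big]^{(1-t/\beta)/2}.$$

Here $\mathbf x,\mathbf y$ are their endpoints, and the inequality is Cauchy–Schwarz followed by Hölder in the eigenbasis.

Integrate over the two extensions. For tame paths their kernels are at most $C\delta\chi_i^2$, with $\chi_i$ centred at the relevant end of $\gamma_i$. Jensen's inequality and the bound on $M_k$ give a factor $C^k(\delta\lambda)^{k(1-t/\beta)}$. Since $t/\beta\le4/\lambda^2$, this is at most $(C\delta\lambda)^k$. ∎

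**Lemma 4.** There is $c_0>0$ such that the following holds for any set $\mathcal B$ of regular boxes and any time interval of length $t\le2\xi^2$. The probability that each box of $\mathcal B$ is visited by fewer than $c_0\lambda$ world lines is at most $\exp(-c_0\lambda\delta t|\mathcal B|/10)$.

*Proof.* Let $U=\frac\delta{10}\sum_{B\in\mathcal B}N_B$, where $N_B$ counts the particles in $B$. Use primes for the system with Hamiltonian $H'=H+U$. We first show that $\langle N_B\rangle'\ge2c_0\lambda$ for each $B\in\mathcal B$.

Add one distinguishable hard-core particle. It either lives in $B$, with Dirichlet boundary conditions, or occupies an auxiliary state of energy zero. The new partition function divided by $Z'$ equals one plus the mean number of world lines that stay in $B$ and close after one period. This ratio is at most $1+|B|$.

Choose a normalized bump $\varphi$ in the middle of $B$, with $\varphi\le C/a$ and $\|\nabla\varphi\|^2\le C/a^2$. For a configuration $S$, put

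$$f_S(x)=\min\Big\{1,\ \min_{y\in S}\frac{\log(1+|x-y|)}{\log(1+\sqrt\xi)}\Big\}.$$

Give the new particle the normalization $\Omega_S$ of the vector $(u\varphi f_S,1)$. We have

$$\|\varphi f_S\|^2\ge1-CN_B/\xi,\qquad\|\nabla(\varphi f_S)\|^2\le Ca^{-2}(1+N_B/\lambda).$$

By (2), for large $C_0$ the new particle has energy at most $-c\delta+C\delta N_B/\lambda$.

A hop $S\to S'$ of an old particle acquires the factor $\langle\Omega_S,\Omega_{S'}\rangle$. This equals $1-O(\delta/\lambda)$ for hops in $B$ and $1$ otherwise. The resulting energy cost is at most $C\delta\langle N_B\rangle'/\lambda$.

Apply the Peierls–Bogoliubov inequality on the range of the isometry $|S\rangle\mapsto\Omega_S\otimes|S\rangle$. It gives

$$c\delta-C\delta\langle N_B\rangle'/\lambda\le T\log(1+|B|)\le C\delta/\lambda,$$

which proves the claim.

Finally, the Hölder and Peierls–Bogoliubov inequalities give

$$\big\langle e^{-\int_0^tU}\big\rangle\le(Z'/Z)^{t/\beta}\le e^{-t\langle U\rangle'}\le e^{-2c_0\lambda\delta t|\mathcal B|/10}.$$

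Markov's inequality finishes the proof. ∎

### 3.3 Integer currents with frozen bonds

This subsection concerns only the $\ell\times\ell$ coarse torus, with unit lattice spacing. For a function $\psi$ on faces, $d\psi$ is the divergence-free current whose value on a bond is the left value of $\psi$ minus the right value. A *class* is a set $\mathfrak g=\pi_0+\{d\psi:\psi\text{ integer}\}$, where $\pi_0$ is an integer current.

A *disc* $(x,r)$ has a face $x$ as its centre and an integer radius $r\ge1$. It contains the faces within distance $r$ and the bonds between them. A random family of discs is *$(\varepsilon,p)$-sparse* if any given pairwise disjoint discs all belong to it with probability at most $\prod_i\varepsilon r_i^{-p}$. By Hölder's inequality, a union of $j$ such families is $(j\varepsilon^{1/j},p/j)$-sparse, whatever their dependence.

Let $\nu_e^0,\nu_e^1,\nu_e^2$ be independent variables with density $\phi(\nu)\propto[\nu(s-\nu)]^{120}$ on $[0,s]$, and let $\bar\nu_e=\sum_c\nu_e^c$. Suppose that some data $\mathcal A$ determine a set $\mathcal F$ of *frozen* bonds, real numbers $\alpha_e$, and a bounded function $\Psi\ge0$. Suppose that, given $\mathcal A$, the variables off $\mathcal F$ have density proportional to

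$$\Psi(\bar\nu)\prod_{e\notin\mathcal F}\prod_c\phi_e(\nu_e^c),\qquad\phi_e(\nu)=\phi(\nu)e^{\alpha_e\nu}.\tag{5}$$

Assume that $\Psi(\bar\nu+d\psi)=\Psi(\bar\nu)$ whenever $\psi$ is integer and $d\psi=0$ on $\mathcal F$.

Let $Z(\mathfrak g)$ be the integral of (5) with $\phi_e(\nu_e^2)$ replaced by $\phi_e(\nu_e^2+\pi_e)$, where $\pi\in\mathfrak g$ vanishes on $\mathcal F$. It does not depend on the choice of $\pi$, and we set it to zero if there is no such $\pi$. Put

$$\mathcal R=\sqrt{Z(\mathfrak g)Z(-\mathfrak g)}\,/Z(0).$$

**Proposition 5.** For each $\eta>0$ there are $s$ and $\varepsilon_0$ with the following property. Suppose that $\mathcal F$ is covered by an $(\varepsilon_0,60)$-sparse family.

1. If $\mathfrak g$ is the class of a horizontal loop around the torus, then $P(\mathcal R\ge\frac12)\to1$ as $\ell\to\infty$.
2. If $\mathfrak g$ is the class of a shortest path between vertices at distance $d\in[2,\ell/5]$, then $E\mathcal R\ge\frac12d^{-\eta}$ for large $\ell$.

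Both statements are uniform over all models satisfying the hypotheses.

*Proof.* Put $X_e=\sum_c\min(\nu_e^c,s-\nu_e^c)^{-2}$. These variables are independent, and $EX_e^{60}\le Cs^{-120}$. If $t^2X_e\le1/4$, then

$$\phi_e(\nu_e^c+t)\,\phi_e(\nu_e^c-t)\ge\phi_e(\nu_e^c)^2e^{-400t^2X_e}.\tag{6}$$

The tilts $\alpha_e$ cancel in this inequality.

**Step 1: one trial.** We perform random trials which remove the integrality of $\psi$ face by face. At each stage there is a set of *unused* variables and a set of *pinned* faces. Let $\mathcal G$ be the group of shifts of the unused variables whose bond sums equal $d\psi$, for some real $\psi$ that is integer on the pinned faces. A bond with no unused variable has bond sum zero.

We maintain the following property. After the used variables are integrated out, the joint weight of the history $\mathcal H$ and the unused variables is $\Psi_{\mathcal H}\prod\phi_e$, with $\Psi_{\mathcal H}$ invariant under $\mathcal G$. Initially all variables are unused and all faces are pinned.

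A trial is specified by a set $\mathcal V$ of unused variables and a nonzero $z\in\mathcal G$ supported in $\mathcal V$. Put

$$p(t)=\prod_{\mathcal V}\phi_e(\nu+tz),\qquad\bar p(t)=\sum_{j\in\mathbb Z}p(j+t).$$

The trial succeeds with probability $\inf_t\bar p(t)/\bar p(0)$. A failure is *smooth* if $400M^2\sum z_e^2X_e\le1$, and *rough* otherwise. Here $M$ is a large integer. We record which of the three outcomes occurs, and integrate out $\mathcal V$.

The new function $\Psi_{\mathcal H}$ is clearly invariant under shifts in $\mathcal G$ that vanish on $\mathcal V$. After a success, it is also invariant under every shift $\mathbf a$ that vanishes on $\mathcal V$ and has $\mathbf a+tz\in\mathcal G$ for some real $t$. To see this, let $m(\nu)$ be $\prod_{\mathcal V}\phi_e$ times the success probability. Then $\sum_jm(\nu+(j+t)z)=\inf\bar p$ does not depend on $t$. The old $\Psi_{\mathcal H}$ is $z$-periodic, so its integral against $m(\nu+tz)$ does not depend on $t$ either.

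We claim that, given $\mathcal A$ and the history,

$$P(\text{smooth failure})\le4/M.\tag{7}$$

Condition further on the orbit $\nu+\mathbb Zz$. The position on this orbit has a log-concave law $q(j)\propto p(j)$. Unimodality gives

$$\bar p(t)\ge\sum_j\min\{p(j),p(j+1)\}=\bar p(0)-\max_jp(j).$$

The failure probability is therefore at most $\max q$.

At a point $j$ where the smoothness condition holds, (6) gives $q(j+M)q(j-M)\ge q(j)^2/4$. So $q\ge q(j)/2$ on $M$ consecutive points, and $q(j)\le2/M$.

Let $j_0$ be a mode, and let $j_1\ge j_0$ be the first point with $q(j_1)\le2/M$. Sum the inequality $q(j_0)q(j_1+i)\le q(j_1)q(j_0+i)$ over $i\ge0$, and do the same on the left. This gives $(\max q)\sum_{q(j)\le2/M}q(j)\le4/M$, which proves (7).

**Step 2: the order of the trials.** Colour the faces $c=0,1$ like a chessboard. At each face $x$ touching no frozen bond, make a trial using the four variables $\nu^c$ around it, with $z=d\mathbf 1_x$. Unpin $x$ if it succeeds. Integrate out all remaining variables $\nu^0,\nu^1$, and call the set of pinned faces $P_0$.

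Fix a large integer $R_0$, and set $R_{k+1}=\lceil R_k^{3/2}\rceil$ and $r_k=\lceil R_k^{5/4}\rceil$. At level $k$, a pin in $P_k$ is *isolated* if no other pin lies at a distance in $(10R_k,R_{k+1}]$ from it. Choose a maximal set of isolated pins more than $10R_k$ apart, and call them *centres*. They are then more than $R_{k+1}$ apart.

Let $\Xi_k$ be the map of the continuous torus that collapses the ball of radius $2r_k$ about each centre to that centre. It is radially linear out to radius $R_{k+1}/2$, and is the identity elsewhere. For large $R_0$, the map

$$\Xi^{(k)}=\Xi_{k-1}\circ\cdots\circ\Xi_0$$

is 2-Lipschitz and moves points by at most $R_k$. It is constant on every disc $(x,r_j)$ about a centre of level $j<k$.

At a centre $x$, try the radii $r=20R_k,40R_k,\dots$ with $2r\le r_k$, stopping at the first success. The trial uses all unused variables in $(x,2r)$, and

$$z=d\chi,\qquad\chi(y)=\chi_0\big(|\Xi^{(k)}(y)-x|/r\big).$$

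Here $\chi_0$ falls linearly from $1$ at $1.2$ to $0$ at $1.8$ and is otherwise constant, so $|z_e|\le4/r$. On success, unpin all faces within $10R_k$ of $x$. The pins remaining after level $k$ form $P_{k+1}$.

Every bond without unused variables either lies in an earlier trial disc or is frozen with both faces pinned. Hence $z$ vanishes on it. Also $\chi=1$ on the pins near $x$ and $\chi=0$ on all other pins. Thus $z\in\mathcal G$.

A function $\psi$ allowed after the trial has a constant value $t$ on $(x,2r)$, and $\psi-t\chi$ was allowed before it. Step 1 therefore preserves the invariance property. The same argument, with $\chi=\mathbf 1_x$, applies to the initial trials.

**Step 3: the pins disappear.** Add two families of discs to the one covering $\mathcal F$.

- The first consists of the discs $(x,r)$ in which $\sum X_e\ge cr^2/M^2$. It contains the disc of every rough failure, where an initial trial is assigned radius two.
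- The second contains $(x,r_k)$ if all trials at the level-$k$ centre $x$ fail smoothly, and $(x,2)$ if the initial trial at $x$ does.

There are at least $c\log R_k$ trials at such a centre. By (7), the second family is $(\varepsilon_0,60)$-sparse for large $M$. By independence and the sixtieth-moment bound for centred sums, so is the first for large $s$. The union of the three families is $(\varepsilon',20)$-sparse, with $\varepsilon'=3\varepsilon_0^{1/3}$.

Define *witnesses* for a face $x$ recursively. A level-0 witness is a disc of radius at most $R_0$ containing $x$. A level-$(k+1)$ witness is one of the following:

- a disc of radius in $(R_k,R_{k+1}]$ within distance $2R_{k+1}$ of $x$;
- the union of level-$k$ witnesses for $x$ and for some $y$ with $10R_k<|x-y|\le R_{k+1}$.

A level-$k$ witness consists of disjoint discs within $4R_k$ of $x$.

If $x\in P_k$, then the family contains either a level-$k$ witness for $x$ or a disc of radius greater than $R_k$ within $2R_k$ of $x$. This follows by induction. A pin surviving level $k$ either has a second pin at the stated distance, or lies in a disc where the trials failed.

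Let $w_k$ be the sum of $\prod\varepsilon'r^{-20}$ over level-$k$ witnesses. Then

$$w_0\le C\varepsilon'R_0^2,\qquad w_{k+1}\le CR_{k+1}^2\big(w_k^2+R_k^{-19}\big).$$

For large $R_0$ and small $\varepsilon_0$, this gives $w_k\le R_k^{-8}$, and hence

$$P(x\in P_k)\le2R_k^{-8}.\tag{8}$$

Stop at the first level $K$ with $R_K\ge\ell^{1/3}$. With probability $1-O(\ell^{-2/3})$ no pin remains. All frozen bonds then lie in trial discs.

**Step 4: shifting the current.** Suppose that no pin remains. Let $f=\pi_0+d\psi$, with $\psi$ real, vanish in all the trial discs of levels $k\ge0$. Then $\pi=\pi_0+d\lfloor\psi\rfloor$ belongs to $\mathfrak g$ and also vanishes there.

Split $Z(\pm\mathfrak g)$ according to the history, and use $\pm\pi$ for that history. This shift changes no used variable. Since $f-\pi\in\mathcal G$, we may then replace $\pi$ by $f$. By Cauchy–Schwarz and (6),

$$\mathcal R\ge E\Big[\mathbf 1_{\mathcal E}\exp\Big(-200\sum_ef_e^2X_e\Big)\,\Big|\,\mathcal A\Big].\tag{9}$$

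Here $\mathcal E$ is the event that no pin remains, that $f$ has been constructed from the history, and that $f_e^2X_e\le1/4$ on every bond.

For statement 1, take $f=d(\vartheta\circ\Xi^{(K)})$, with the multivalued function $\vartheta(y)=y_2/\ell$. Then $|f_e|\le2/\ell$. The law of large numbers gives $\sum f_e^2X_e\le Cs^{-2}$ with probability tending to one, which proves statement 1.

For statement 2, take a circle-valued function $\vartheta$ that winds by $+1$ and $-1$ around the two endpoints. Choose it constant beyond distance $2d$ from their midpoint, with gradient at most $C/\mathrm{dist}$. Here $\mathrm{dist}$ is the distance to the nearer endpoint.

By (8), with probability at least $0.9$ no level-$k$ centre lies within $R_{k+1}$ of an endpoint, for any $k$. Then $\Xi^{(K)}$ moves each point by at most $\mathrm{dist}/10$. So $f=d(\vartheta\circ\Xi^{(K)})$ has the form $\pi_0+d\psi$, is supported within distance $Cd$ of the endpoints, and obeys $|f_e|\le C/(1+\mathrm{dist})$.

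For large $s$, Markov's inequality shows that $\mathcal E$ holds together with $\sum f_e^2X_e\le Cs^{-2}\log d$, with probability at least $1/2$. Statement 2 follows from (9). ∎

### 3.4 Mapping the world lines to integer currents

Take $s$ and $\varepsilon_0$ from Proposition 5. We will choose small constants $\delta\tau_1$, $\theta$ and $\delta\tau$, in this order, with $\tau\le\min(\tau_1,10^{-3}\xi^2)$. Put $\kappa=\kappa_\tau$ and $N_*=\theta\lambda a^2\kappa$. Note that $N_*\to\infty$ as $\delta\to0$.

Fix the potential and the configuration outside the time window $(0,\tau)$. We add auxiliary randomness in three stages.

**Eligible paths.** Let $e=(B,B')$ be calm. Mark a path from $x\in B$ to $y\in B'$ as *eligible for $e$* with probability $\kappa\,dQ_{xy}/dw\le1$. An eligible path thus has weight $\kappa Q_{xy}$. Let $N_e$ be the number of these paths.

**Red paths.** Draw independent variables $\nu_e^c$ with density $\phi$. Put $n_e=\lfloor\bar\nu_e\rfloor$ and $m_e=N_e-n_e$. If $m_e\ge N_*$, *accept* $e$ with probability

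$$\frac{(m_e+n_e)!}{m_e!\,(m_e+3s)^{n_e}}\in[1-9s^2/N_*,\,1].$$

On an accepted bond, colour a uniformly chosen set of $n_e$ eligible paths red. All other paths are blue. A particular red set is selected with probability $n_e!\,(m_e+3s)^{-n_e}$.

**Candidates.** Consider every red starting point $x$ and red ending point $y$ in the two boxes of an accepted bond. Their *candidate* is the actual path if one joins them, and an independent sample of $Q_{xy}$ otherwise.

For the correlation function we also fix two sites $x_0,x_1$, in black boxes $B_0,B_1$ more than $100Da$ apart. They receive candidates as though they were additional red starting points, with their own labels.

An accepted bond is *spoiled* if one of its candidates meets a blue path, or meets a candidate with a different starting label and a different ending label. Let $\mathcal F$ consist of the spoiled bonds and the bonds that were not accepted.

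The data $\mathcal A'$ consist of:

- the potential and the configuration outside the window;
- the blue paths with their marks, the accepted bonds, and all candidates;
- the variables $\nu^c_e$ and the red paths on $\mathcal F$.

Let $K_B$ be the number of red endpoints in box $B$ whose partner remains unknown. Off $\mathcal F$, every matching of these endpoints is free of collisions. The product of the candidate laws is the same for every matching. There are $\prod_BK_B!/\prod_en_e!$ matchings with given bond counts. The weight of the remaining variables is therefore a factor depending only on $\mathcal A'$, times

$$\prod_BK_B!\ \mathbf 1\Big\{\sum_{e\ni B,\,e\notin\mathcal F}n_e=K_B\Big\}\ \prod_{e\notin\mathcal F}\Big(\frac\kappa{m_e+3s}\Big)^{n_e}\prod_c\phi(\nu_e^c).\tag{10}$$

Let $\mathcal A$ include in addition the two fluxes of the current $(n_e)$ around the torus. Then (10) has the form (5), with $\alpha_e=\log[\kappa/(m_e+3s)]$. The constraints and the factors depending on the fractional parts of $\bar\nu_e$ go into $\Psi$.

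**Lemma 6.** The constants can be chosen so that $\mathcal F$ is covered by an $(\varepsilon_0,60)$-sparse family.

*Proof.* We construct eight families, each $(\varepsilon,480)$-sparse with $\varepsilon$ as small as desired. Their union then suffices. Each disc is centred at a face next to the bond in question. Except in the first family, the estimates hold for every fixed potential.

*1. The bond is not calm.* Use radius $\lceil100\lambda\rceil$. Lemma 1 applies, and disjoint discs are independent.

*2. A world line that is not tame comes within $10Da$ of a calm bond during $[-2\xi^2,2\xi^2]$.* Use the same radius. Such a line contains a nearby segment that starts at a jump or at time $-2\xi^2$, and is stopped on reaching displacement $\lambda\xi/3$. The total $w$-weight of these segments is at most $\delta^{-C}e^{-c\lambda^2}$.

Remove one such segment from each disc. What remains is bounded by a trace of factors $e^{-t_iH}$, with $\sum t_i=\beta$, separated by operators of norm at most one. By Hölder's inequality this trace is at most $Z$. The segment bounds therefore multiply.

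In the remaining families we consider only calm bonds not covered by case 2, so all the relevant paths are tame. Let $I=[-\tau_1,\tau+\tau_1]$.

*3. Fewer than $c_0\lambda$ world lines visit the black box during $I$.* Lemma 4 applies, with discs of fixed radius.

Otherwise, choose one visitor uniformly. If its diameter on $I$ is at most $a$, sample a *detour* with the same endpoints. The detour passes through uniformly chosen points of the black and white boxes at times $0$ and $\tau$. It consists of three independent $Q$-paths.

*4. The visitor has diameter greater than $a$, or its detour meets another world line.* Use the smallest disc containing the paths involved. Paths in disjoint discs are distinct, so Lemma 3 applies jointly. By the exit bound and (3), a disc of radius $r$ contributes at most

$$\frac{C}{c_0\lambda}\Big[(\delta\lambda)\tau_1+(\delta\lambda)^2a^2\frac{\tau_1}\lambda\Big]e^{-cr}\le C\delta\tau_1e^{-cr}.$$

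This fixes $\delta\tau_1$.

*5. The detour meets no other world line, but $N_e<N_*+3s$.* Use a fixed radius large enough to contain the visitor and the detour. In all the given disjoint discs, replace the visitor by its detour and mark the detour eligible. This produces an allowed configuration.

For given endpoints, the deleted path has total weight at most $C/\tau_1$. The law of the detour is at most $(a^4\kappa\kappa_{\tau_1}^2)^{-1}$ times its weight as a marked path. In the new configuration there are at most $N_*+3s+1$ choices for the detour. Each disc thus contributes at most

$$\frac{C(N_*+3s+1)}{c_0\lambda\,\tau_1a^4\kappa\kappa_{\tau_1}^2}\le C(\delta\tau_1)\,\theta ,$$

where the last constant depends only on $\delta\tau_1$. This fixes $\theta$.

*6. We have $N_e\ge N_*+3s$, but $e$ is not accepted.* These are independent coin failures, each of probability at most $9s^2/N_*\to0$.

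*7. A candidate meets a blue path.* Use the smallest disc containing the blue path and the candidates and red paths involved. Any $j$ specified eligible paths are all red with probability at most $(3s/N_*)^j$.

Lemma 3 therefore bounds the joint intensity of red paths by a product measure. In it, each red path has independent uniform endpoints in its two boxes and law $Q$ between them. Its total mass per bond is

$$K_*=C\delta\lambda\cdot\kappa a^4\cdot3s/N_*\le Cs/\theta ,$$

which does not depend on $\tau$. At most two red paths supply the endpoints of a candidate. By (3), each disc contributes at most $C(1+K_*)^2\delta\tau\,e^{-cr}$. This fixes $\delta\tau$.

*8. Two candidates with distinct labels meet.* Use a fixed radius. At most four red paths supply their endpoints. Under the product measure just described, the two candidates are independent.

At least one of them starts at neither $x_0$ nor $x_1$. Its law is at most $w/(\kappa a^4)$. By (3), each disc contributes at most $C(1+K_*)^4\tau/(\lambda\kappa a^4)$, which tends to zero with $\delta$.

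These cases cover every frozen bond. ∎

### 3.5 SF density

Given $\mathcal A'$, the horizontal displacement of the world lines in the window, divided by $L$, equals a constant plus the horizontal flux of $(n_e)$. Let $q$ be the conditional law of this integer flux, and put $\alpha=1-\max q$.

For the winding class, $Z(\pm\mathfrak g)/Z(0)$ is the ratio of the conditional probabilities of neighbouring flux vectors. Cauchy–Schwarz gives

$$E[\mathcal R\mid\mathcal A']\le\sum_j\sqrt{q(j+1)q(j-1)}\le3\sqrt\alpha .$$

Also $\operatorname{Var}q\ge\alpha/4$.

By Proposition 5 and Lemma 6, with disorder probability tending to one, the thermal mean of $\mathcal R$ is at least $0.45$. The mean conditional variance of the flux is then at least $0.45^2/36>0.005$.

There are $\lfloor\beta/\tau\rfloor$ disjoint windows, all with the same law. They are independent given the configurations at their ends, so their conditional variances add. Hence

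$$\rho_s\ge\frac T2\Big\lfloor\frac\beta\tau\Big\rfloor\times0.005\ge\frac{10^{-3}}\tau\ge\delta .$$

### 3.6 Correlation functions

The trace $\operatorname{Tr}(e^{-\beta H}b_{x_1}^\dagger b_y)$ sums over configurations in which, at time zero, one line ends at $y$ and another starts at $x_1$. Apply the same marking procedure to these configurations, and sum over $y\in B_0$. Keep only those in which the line from $x_1$ is red and lies on an unspoiled bond. Treat $y$ as an unmatched red starting point, and give it candidates.

The resulting data have the same form as $\mathcal A'$, with the same data-dependent factor. In (10), $K_{B_0}$ is lowered by one and $K_{B_1}$ is raised by one. There are $K_{B_0}$ choices for $y$. The combinatorial factor is therefore multiplied by $K_{B_1}+1\ge1$.

With $\mathfrak g$ the corresponding path class, it follows that

$$\sum_{y\in B_0}G(x_1-y)\ge E\frac{Z(\mathfrak g)}{Z(0)},\qquad\sum_{y\in B_1}G(x_0-y)\ge E\frac{Z(-\mathfrak g)}{Z(0)}.$$

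The geometric mean of the right sides is at least $E\mathcal R\ge\frac12d^{-\eta}$.

Take $x_0=0$, and take $B_1$ within $2a$ of $x$, so that $d\le|x|/\xi$. Since $G$ is even, both left sides are at most $\sum_{|y-x|\le C_1\xi}G(y)$, for a suitable $C_1$. This completes the proof of (a).

### 3.7 The insulating side

We now prove (b). For a finite set $S$ with free boundary conditions, put $s_x=b_x+b_x^\dagger$ and

$$\mathcal C_S(x,y;t)=\langle s_xs_y(t)\rangle_S\in[0,1],\qquad K_S(x,y)=\int_0^\beta\mathcal C_S(x,y;t)\,dt .$$

The imaginary time $t$ is taken modulo $\beta$, and $K_S$ is symmetric. We use Theorem 2.4(b) of [6]. It states that, for any potential, $S\subset S'$, $z\in S$ and $y\in S'\setminus S$,

$$\mathcal C_{S'}(z,y;t)\le\sum_{\substack{x\in S,\ x'\in S'\setminus S\\x\sim x'}}\int_0^\beta\mathcal C_S(z,x;t')\,\mathcal C_{S'}(x',y;t-t')\,dt' .\tag{11}$$

Integration over $t$ gives the same inequality for $K$, without the time integral.

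We first bound resonances. Let $\Delta_S$ be the gap between the two lowest ground-state energies of the particle-number sectors. The operator $s_x$ changes the particle number. Split the spectral sum according to whether the initial state lies within $\Delta_S/2$ of the ground-state energy. For $t\le\beta/2$, this gives

$$\mathcal C_S(x,x;t)\le e^{-t\Delta_S/2}+\min\{1,2^{|S|}e^{-\beta\Delta_S/4}\}.$$

By symmetry in $t$ and Cauchy–Schwarz, $\max K_S\le C|S|/\Delta_S$ for every $\beta$.

The spatial mean of $v$ on $S$ is Gaussian with variance $\sigma^2/|S|$, and is independent of the remaining components. It shifts the energy of the $N$-particle sector by $N$ times itself. A union bound over pairs of sectors gives

$$P(\max K_S>t)\le C|S|^4/(\sigma t).\tag{12}$$

Set $L_k=50^k\lceil\lambda^2\xi\rceil$ and $\gamma_k=2^k\lambda^{3/2}$. A level-$k$ rectangle is a rectangular union of cells of the $L_k$-grid, with at most three cells per side. Call it *good* if $K_S(z,y)\le e^{-\gamma_k}$ whenever $|z-y|_\infty\ge L_k$. Let $p_k$ be the largest probability that such a rectangle is bad.

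Suppose that a level-0 rectangle is regular. Drop the hard-core constraint on the open world line, and sum over its temporal windings. Since now $\mu_0-4+v\ge V+\delta$, comparison with the reference walk gives

$$K_S(z,y)\le C\int_0^\infty e^{-\delta t/2}p_t(z,y)\,dt\le C\delta^{-1}e^{-c|z-y|/\xi}.$$

The rectangle is therefore good, and Lemma 1 gives $p_0=o(1)$.

Next let $S'$ have level $k+1$. Suppose that it contains no two disjoint bad level-$k$ rectangles, and that $\max K_{S'}\le e^{\gamma_k}$. The union of its bad rectangles has diameter at most $6L_k$. If $|z-y|_\infty\ge50L_k$, then one of the two points is at least $22L_k$ from this union.

Starting from that point, apply (11) six times. Each time, take $S$ to be the intersection of $S'$ with the $3\times3$ block of cells around the current point. Each step moves at most $3L_k$ and gains a factor $12L_ke^{-\gamma_k}\le e^{-\gamma_k/2}$. Thus $K_{S'}(z,y)\le e^{-2\gamma_k}$, and $S'$ is good.

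Disjoint rectangles are independent. Using (12) and $\sigma\ge\delta$, we obtain

$$p_{k+1}\le Cp_k^2+e^{-\gamma_k/2},\qquad\text{hence}\qquad p_k\le e^{-2^k}.$$

Finally, choose $k$ with $3L_k\le|x|_\infty<3L_{k+1}$. Apply (11) once on the torus, using the $3\times3$ block around the origin. This gives $G(x)\le e^{-\gamma_k/2}+p_k$. Since $\log2/\log50>1/6$, part (b) follows. For smaller $|x|$ it is trivial.

### 3.8 Phase diagram and quantum critical point

Put $\mu_*(\sigma)=\frac{\sigma^2}{4\pi}\log\frac1{\sigma^2}$.

**Corollary.** For each $\varepsilon\in(0,1)$ and $\eta>0$ there are $\sigma_0,\delta_1>0$ such that the following hold for $0<\sigma<\sigma_0$.

- If $4-\delta_1\le|\mu_0|\le4+(1-\varepsilon)\mu_*(\sigma)$, the model is in the KT phase of part (a) at all sufficiently low positive temperatures.
- If $|\mu_0|\ge4+(1+\varepsilon)\mu_*(\sigma)$, then $G$ decays faster than every power, uniformly in $T$ and $L$.

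*Proof.* Take $A=8\pi/\varepsilon$ and $\delta_*=\varepsilon\mu_*/2$. For small $\sigma$,

$$(1-o(1))\log\sigma^{-2}\le\log(1/\delta_*)\le\log\sigma^{-2}.$$

Thus $\sigma^2\le A\delta/\lambda$ for all $\delta\in[\delta_*,\delta_0/2]$. Part (b) with $\delta=\delta_*$ gives the second statement. As $\delta$ runs through this interval, $4+\sigma^2\lambda/4\pi-\delta$ covers the range in the first statement, with $\delta_1=\delta_0/4$. ∎

Both bounds are uniform as $T\to0$. Restoring $J$ and inverting the boundary, we obtain the QCP for a mean potential just outside the clean band:

$$\boxed{\ \sigma_c^2=(1+o(1))\,\frac{4\pi J\,(|\mu_0|-4J)}{\log\big[J/(|\mu_0|-4J)\big]}\qquad\text{as }|\mu_0|\downarrow4J .\ }$$

For $\sigma^2\le(1-\varepsilon)\sigma_c^2$, the correlation function decays rapidly at every temperature. For $(1+\varepsilon)\sigma_c^2\le\sigma^2<\sigma_0^2J^2$, there is a KT phase.

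## 4. Discussion

The simulations of [9] were made well inside the band, where $T_{\rm KT}$ decreases with disorder. The Corollary shows that this monotonicity fails near the band edge: $T_{\rm KT}$ is zero at small $\sigma$ and becomes positive as $\sigma$ grows. The mechanism is visible in (1). The one-particle wave function adapts to the potential on all scales below $\xi$, and each scale lowers its energy by a comparable amount. Their sum is $\sigma^2\lambda/4\pi$.

Reference [9] also compared the transition with percolation of the sites whose potential lies in the clean SF band, $|\mu_0+v_x|\le4J$. It found superfluidity at a fraction of such sites below the classical threshold. Our result proves this effect in the regime treated here. When $|\mu_0|>4J$, that fraction is less than $1/2$, while the site-percolation threshold exceeds $0.556$ [21]. The in-band sites form only finite clusters, yet $\rho_s>0$ at positive temperature.

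In the KT phase of part (a), $\rho_s\ge\lambda^2T$, well above $2T/\pi$. The complex-rotation bound [22], which is unaffected by on-site potentials, bounds $G$ from above by a power at every $T>0$. The order is therefore quasi-long-range.

The result has definite limits. It does not reach the value $\mu_0=-2J$ simulated in [9] or the strong-disorder QCP found there. It does not determine $z\nu$, the exact $T_{\rm KT}$, or the size of the jump in $\rho_s$. On the insulating side we have proved decay of $G$, but we have not estimated $\rho_s$ or the compressibility.

## 5. Conclusion

We proved that two-dimensional hard-core bosons in a quenched Gaussian potential have a KT phase, with positive SF density and a power-law lower bound on correlations. At weak disorder this phase extends beyond the clean band, up to

$$|\mu_0|=4J+(1+o(1))\frac{\sigma^2}{4\pi J}\log\frac{J^2}{\sigma^2},$$

and no further. The constant $1/4\pi$ is exact.

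## References

1. J. M. Kosterlitz and D. J. Thouless, J. Phys. C **6** (1973) 1181; D. R. Nelson and J. M. Kosterlitz, Phys. Rev. Lett. **39** (1977) 1201.
2. J. Fröhlich and T. Spencer, Commun. Math. Phys. **81** (1981) 527.
3. P. Lammers, Probab. Theory Relat. Fields **182** (2022) 531; D. van Engelenburg and M. Lis, Commun. Math. Phys. **399** (2023) 85; M. Aizenman, M. Harel, R. Peled and J. Shapiro, arXiv:2110.09498.
4. P. Dario and C. Garban, arXiv:2311.16546; P. Dario, D. van Engelenburg and C. Garban, arXiv:2604.24743.
5. T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61** (1988) 2582.
6. L. Heeney, M. Lis, K. Ryan and D. Ueltschi, arXiv:2612.37706.
7. OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas* and *Ground-state condensation in the dilute hard-sphere gas*, preprints (2026), github.com/openai/math.
8. M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40** (1989) 546.
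9. H. Kuroyanagi, M. Tsukamoto and M. Tsubota, arXiv:0909.3563.
10. J. P. Álvarez Zúñiga, D. J. Luitz, G. Lemarié and N. Laflorencie, arXiv:1412.5595; R. Ng and E. S. Sørensen, arXiv:1501.05981.
11. G. M. Falco, T. Nattermann and V. L. Pokrovsky, arXiv:0811.1269; G. Bertoli, V. P. Michal, B. L. Altshuler and G. V. Shlyapnikov, arXiv:1708.03628.
12. W. Krauth, N. Trivedi and D. Ceperley, Phys. Rev. Lett. **67** (1991) 2307.
13. E. L. Pollock and D. M. Ceperley, Phys. Rev. B **36** (1987) 8343.
14. M. Hairer and C. Labbé, Electron. Commun. Probab. **20** (2015), no. 43.
15. F. J. Dyson, Phys. Rev. **106** (1957) 20; E. H. Lieb and J. Yngvason, J. Stat. Phys. **103** (2001) 509.
16. C.-E. Pfister, Commun. Math. Phys. **79** (1981) 181.
17. P. Gács, J. Stat. Phys. **103** (2001) 45; B. Durand, A. Romashchenko and A. Shen, J. Comput. Syst. Sci. **78** (2012) 731.
18. C. Garban and A. Sepúlveda, J. Eur. Math. Soc. **26** (2024) 639.
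19. H. von Dreifus and A. Klein, Commun. Math. Phys. **124** (1989) 285; M. Campanino, A. Klein and J. F. Perez, Commun. Math. Phys. **135** (1991) 499.
20. T. Delmotte, Rev. Mat. Iberoam. **15** (1999) 181.
21. J. van den Berg and A. Ermakov, Random Struct. Algorithms **8** (1996) 199.
22. T. Koma and H. Tasaki, Phys. Rev. Lett. **68** (1992) 3248; C. Benassi, J. Fröhlich and D. Ueltschi, Ann. Henri Poincaré **18** (2017) 2831.
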